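\documentclass[reqno,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem*{Remarks*}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\EE}{{\bf E}}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\tra}{{}^t}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
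\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Values of $E$-functions satisfy Ritt's factorization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ritt proved that an exponential sum is, in an essentially unique way, a product of irreducible sums and of polynomials in a single exponential. Recently, Fischler and Rivoal have shown that the ring $\EE$ of values of $E$-functions at algebraic points is neither noetherian nor factorial, and have raised the question of its factorization properties. We answer it by proving that Ritt's theorem holds in $\EE$. In particular $\EE$ is integrally closed, it has greatest common divisors, and its irreducible elements are prime. We also give explicit prime elements, such as the values of Bessel's function $J_0$ at non-zero algebraic points. The proof describes $\EE$ as a union of coordinate rings of algebraic groups, whose divisor classes become trivial in $\EE$ by a $p$-adic argument.
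\end{abstract}

\section{Introduction}

Let $\Qbar$ be the field of algebraic numbers in $\C$. An $E$-function is a series $f(z)=\sum_{k\ge0}a_kz^k/k!\in\Qbar[[z]]$ with the following two properties. It is holonomic, that is, it satisfies a non-zero linear differential equation with coefficients in $\Qbar(z)$. Moreover, for some $C>0$ and all $k$, the number $C^{k+1}$ bounds both the moduli of the conjugates of $a_k$ and a common denominator of $a_0,\ldots,a_k$. These functions go back to Siegel \cite{siegel}. They form a ring, which we denote by $\calE$. Their values at algebraic points form the ring
$$\EE=\{f(1),\ f\in\calE\}\subset\C,$$
which contains $e^\alpha$ and $J_0(\alpha)$ for all $\alpha\in\Qbar$.

The algebraic relations between given elements of $\EE$ are described by the theorems of Siegel--Shidlovskii \cite{shid} and Beukers \cite{beukers}. Much less is known about divisibility in $\EE$. The difficulty is that a factor of $f(1)$ may be the value of any $E$-function, even one with no visible link to the differential equation of $f$.

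For exponential sums $\sum_j\alpha_je^{\beta_jz}$ with $\alpha_j,\beta_j\in\C$, the theory of divisibility is classical \cite{ritt}. Such a sum is called simple, with support $\Q\beta$, if it equals $S(e^{\beta z})$, where $\beta\neq0$ and $S$ is a non-constant polynomial such that $S(0)\ne0$.

\begin{thmx}[Ritt]\label{thritt}
In the ring of exponential sums, every non-zero element is the product of a unit, of finitely many simple sums with pairwise distinct supports, and of finitely many irreducible sums. The factors are unique up to order and to multiplication by units.
\end{thmx}

By the Lindemann--Weierstrass theorem, the numbers $\sum_j\alpha_je^{\beta_j}$ with $\alpha_j,\beta_j\in\Qbar$ behave like exponential sums. However they make up only a small part of $\EE$. For the whole ring, the following result has been obtained very recently \cite{notfield}.

\begin{thmx}[Fischler--Rivoal]\label{thFR}
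The ring $\EE$ is neither noetherian nor factorial. The numbers $e+1$ and $J_0(1)$ are not units of $\EE$.
\end{thmx}

Factoriality fails because $e-1=\prod_{\zeta^n=1}(e^{1/n}-\zeta)$ for every $n$. In the same paper, Fischler and Rivoal propose to study the factorization properties of $\EE$. They point out that one first has to know its units, and they state the conjecture that these are the numbers $\alpha e^\beta$ with $\alpha\in\Qbar^*$ and $\beta\in\Qbar$.

Our main result settles both questions. It shows that identities like the one above are the only obstruction to unique factorization. We say that an element of $\EE$ is \emph{simple}, with \emph{support} $\Q\beta$, if it equals $S(e^\beta)$ with $\beta\in\Qbar^*$, $S\in\Qbar[X]$ non-constant and $S(0)\neq0$. As usual, an element is \emph{prime} if it generates a non-zero prime ideal.

\begin{theo}\label{th1}
Every non-zero $\xi\in\EE$ can be written as
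\begin{equation}\label{eqfacto}
\xi=\alpha e^{\beta}\,s_1\cdots s_r\,p_1\cdots p_t\qquad (r,t\ge0),
\end{equation}
where $\alpha\in\Qbar^*$, $\beta\in\Qbar$, the $s_i$ are simple with pairwise distinct supports, and the $p_j$ are prime elements of $\EE$. The $s_i$ and the $p_j$ are unique up to order and to multiplication by units, and the units of $\EE$ are the numbers $\alpha e^\beta$.

Moreover $\EE$ is integrally closed, and any two elements of $\EE$ have a greatest common divisor.
\end{theo}

\begin{Remarks*}
-- A simple element is never irreducible. Hence Theorem~\ref{th1} implies that the irreducible elements of $\EE$ are prime.

-- Theorem~\ref{th1} is a statement about numbers. It says nothing on common transcendental zeros of two $E$-functions. For the conjectural factorization theory of the functions themselves, we refer to \cite{zeros}.
\end{Remarks*}

To our knowledge, no element of $\EE$ was known to be irreducible. Our second result provides many.

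\begin{theo}\label{th2}
$(i)$ Let $n\ge2$, and let $\tra(f_1,\ldots,f_n)\in\calE^n$ be a non-zero solution of a system $Y'=MY$ with $M\in M_n(\Qbar[z,1/z])$. Assume that the identity component of the differential Galois group of this system acts transitively on its non-zero solutions. Then $P(f_1(\alpha),\ldots,f_n(\alpha))$ is prime in $\EE$ for any $\alpha\in\Qbar^*$ and any irreducible $P\in\Qbar[X_1,\ldots,X_n]$.

$(ii)$ Let $\beta_1,\ldots,\beta_n\in\Qbar$ be linearly independent over $\Q$. Let $P$ be a Laurent polynomial such that $P(X_1^k,\ldots,X_n^k)$ is irreducible in $\Qbar[X_1^{\pm1},\ldots,X_n^{\pm1}]$ for every $k\geq1$. Then $P(e^{\beta_1},\ldots,e^{\beta_n})$ is prime in $\EE$.
\end{theo}

The assumption in $(i)$ holds when the Galois group contains ${\rm SL}_n$ or ${\rm Sp}_n$. For the equation $zy''+y'+zy=0$ satisfied by $J_0$, this group is ${\rm SL}_2$ (see \cite{kolchin}). In $(ii)$ one may take $P=1+X_1+X_2$. We obtain the following examples.

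\begin{coro}\label{cor1}
The number $1+e+e^{\sqrt2}$, and the numbers $J_0(\alpha)$ with $\alpha\in\Qbar^*$, are prime in $\EE$.
\end{coro}

For instance, if $J_0(1)=f(1)g(1)$ for two $E$-functions $f$ and $g$, of any orders, then $f(1)$ or $g(1)$ has the form $\alpha e^\beta$. Since $\EE$ is integrally closed, Corollary~\ref{cor1} also produces explicit numbers outside its field of fractions.

\begin{coro}\label{cor2}
Let $\alpha\in\Qbar^*$ and $n\ge2$. No $n$-th root of $J_0(\alpha)$ is a quotient of two values of $E$-functions at algebraic points.
\end{coro}

Given a number field $\K$, let $\EE_\K$ be the ring of the values $f(1)$ with $f\in\calE\cap\K[[z]]$. Greatest common divisors can be found without extending the field of coefficients.

\begin{theo}\label{th3}
Any two elements of $\EE_\K$ have a greatest common divisor in $\EE_\K$, and it is also their greatest common divisor in $\EE$.
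\end{theo}

Thus in $\EE_\Q$ the numbers $\sin1$ and $1-\cos1$ have greatest common divisor $\sin(1/2)$. This example shows that one cannot stay within the ring generated by the values of the solutions of the initial differential equations.

\medskip

The link between values of $E$-functions and homogeneous spaces under differential Galois groups is due to Beukers \cite{beukers} and Andr\'e \cite{andreasens}. We use it to write $\EE$ as a directed union of coordinate rings of connected algebraic groups. These rings need not be factorial, but their class groups are finite. The main point is that every divisor class becomes trivial in $\EE$, and this amounts to proving that certain $n$-th roots of $E$-functions are again $E$-functions. Roots of $E$-functions have been studied in \cite{zeros}. Here we bound their denominators by lifting idempotents over $p$-adic discs. Finiteness of the number of prime factors then follows from a classical argument of Kummer theory; related statements for commutative groups appear in \cite{zannier} and \cite{bgh}.

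The paper is organized as follows. In \S\ref{sec2} we recall the results of Andr\'e and Beukers that we need, and prove Proposition~\ref{proproots} on roots. In \S\ref{sec3} we describe $\EE$ in terms of algebraic groups. Theorem~\ref{th1} is proved in \S\ref{sec4}, Theorem~\ref{th2} in \S\ref{sec5}, and Theorem~\ref{th3} in \S\ref{sec6}.

\section{Main tools}\label{sec2}

\subsection{Solutions of $E$-operators}

Let $\calN$ be the ring of finite sums $\sum z^a(\log z)^kf_{a,k}(z)$ with $a\in\Q$, $k\ge0$ and $f_{a,k}\in\calE$. It is stable under $d/dz$. We regard its elements both as formal series and as holomorphic functions on the universal cover of $\C^*$. Evaluation at $z=1$, with $\log 1=0$, is a surjective ring morphism $\ev:\calN\to\EE$.

We shall use the following two results. The first one is contained in \cite[Th\'eor\`emes 4.2 and 4.3]{andre}, and the second one in \cite[Proposition 4.1]{beukers}.

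\begin{thmx}[Andr\'e]\label{thandre}
Every $E$-function satisfies a monic linear differential equation with coefficients in $\Qbar[z,1/z]$ which has a basis of solutions in $\calN$.
\end{thmx}

\begin{thmx}[Beukers]\label{thbeukers}
If $f\in\calE$ and $f(1)=0$, then $f(z)/(z-1)\in\calE$.
\end{thmx}

In the rest of \S\ref{sec2} we fix $m\ge1$ and let $x=z^{1/m}$. If an $E$-function vanishes at $0$, its quotient by $z$ is an $E$-function. Therefore
$$\calN\cap\Qbar[[x]]=\calE[x]=\bigoplus_{j=0}^{m-1}x^j\calE
\qquad\mbox{and}\qquad
\calN\cap\Qbar((x))=\calE[x,1/x].$$

Let $\K$ be a number field and $y=\sum_kb_kx^k\in\K[[x]]$. For $\sigma\in\Gal(\Qbar/\Q)$ we write $y^\sigma=\sum_k\sigma(b_k)x^k$. Given an integer $N\ge2$ and a place $v$ of $\K$ above a prime $p$, normalized by $|p|_v=1/p$, we let
\begin{equation}\label{eqnorm}
\|y\|_{v,N}=\max_{k<N}|b_k|_v\,\rho^k,\qquad
\rho=\rho_{v,N}=\begin{cases}p^{-1/(m(p-1))}&\mbox{if }p\le N,\\ 1&\mbox{if }p>N.\end{cases}
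\end{equation}

\begin{lem}\label{lemcrit}
A series $y\in\K[[x]]$ belongs to $\calE[x]$ if, and only if, the following conditions hold:
\begin{itemize}
\item[$(a)$] $y$ is holonomic.
\item[$(b)$] Each $y^\sigma$ is entire, and $|y^\sigma(x)|\le\exp(C(1+|x|^m))$ for some $C>0$.
\item[$(c)$] $\sum_v\log^+\|y\|_{v,N}=O(N)$, where $v$ runs through the finite places of $\K$.
\end{itemize}
\end{lem}

\begin{proof}
Write $y=\sum_{j<m}x^jf_j(z)$ with $f_j=\sum_la_{j,l}z^l/l!$, so that $a_{j,l}=l!\,b_{ml+j}$. Each $x^jf_j(x^m)$ is a linear combination of the series $y(\zeta x)$ with $\zeta^m=1$. Hence $(a)$ means that the $f_j$ are holonomic, and $(b)$ means that the conjugates of the $a_{j,l}$ grow at most geometrically.

Let $k=ml+j<N$, and let $S_p(l)$ be the sum of the digits of $l$ in base $p$. If $p>N$ then $|l!|_v\,\rho^{-k}=1$. If $p\le N$, Legendre's formula gives
$$1\le|l!|_v\,\rho^{-k}=p^{(S_p(l)+j/m)/(p-1)}\le N^3.$$
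There are $O(N/\log N)$ places with $p\le N$. Thus $(c)$ is equivalent to
$$\sum_v\log^+\max_{ml+j<N}|a_{j,l}|_v=O(N),$$
which is the required bound on the common denominators.
\end{proof}

\begin{lem}\label{lemrankone}
Let $y\in\calN\setminus\{0\}$ be such that $y'/y\in\Qbar[x,1/x]$. Then $y=\alpha z^ae^{\beta z}$ with $\alpha\in\Qbar^*$, $a\in\Q$ and $\beta\in\Qbar$.
\end{lem}

\begin{proof}
The leading coefficient of $y$, as a polynomial in $\log z$, satisfies the same first-order equation as $y$. So it is proportional to $y$, and $y$ is a Puiseux series. It follows that $y=\alpha z^a\exp Q(x)$ with $\alpha\in\Qbar^*$, $a\in\Q$ and $Q\in x\Qbar[x]$. We have $\exp Q\in\calE[x]$, whence $\deg Q\le m$.

Let $\beta$ be the coefficient of $x^m$ in $Q$, and write
$$\exp(Q(x)-\beta x^m)=\sum_{j<m}x^j\sum_{l\ge0}a_{j,l}\frac{z^l}{l!}.$$
This function and its conjugates have order at most $m-1$ in $x$. Therefore the conjugates of $a_{j,l}$ tend to $0$ faster than any geometric sequence. Since the function belongs to $\calE[x]$, the denominators of the $a_{j,l}$ grow at most geometrically. Hence $a_{j,l}=0$ for $l$ large, and $Q=\beta x^m$.
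\end{proof}

\subsection{Roots of $E$-functions}

The next proposition is the arithmetic part of the proof of Theorem~\ref{th1}. For $g=\tra(g_1,\ldots,g_r)$ and $\mu=(\mu_1,\ldots,\mu_r)$ we write $g^\mu=g_1^{\mu_1}\cdots g_r^{\mu_r}$ and $|\mu|=\mu_1+\cdots+\mu_r$.

\begin{prop}\label{proproots}
Let $n\geq1$, and let $g_1,\ldots,g_r\in\Qbar[[x]]$ be holonomic series, not all vanishing at $0$. Assume that the monomials $g^\mu$ with $|\mu|=n$ belong to $\calE[x]$ and generate the unit ideal of $\calE[x,1/x]$. Then $g_1,\ldots,g_r\in\calE[x]$.
\end{prop}

\begin{proof}
The ideal of $\calE[x]$ generated by these monomials contains a power $x^k$, and also a series with non-zero constant term. Since $\calE[x]/(x^k)=\Qbar[x]/(x^k)$, it is the unit ideal. We may therefore write
$$g_1g_1^*+\cdots+g_rg_r^*=1,$$
where each $g_j^*$ is an $\calE[x]$-linear combination of the $g^\mu$ with $|\mu|=n-1$. The matrix $\Pi=g\,\tra g^*=(g_ig_j^*)_{i,j}$ satisfies $\Pi^2=\Pi$ and $\Pi g=g$, and its trace is $1$.

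Let $\mathcal F$ be the finite set formed by the entries of $\Pi$ and by the series $g^\mu$ and $(g^*)^\mu$ with $|\mu|=n$. Then $\mathcal F\subset\calE[x]$. All series under consideration have their coefficients in some number field $\K$. We have to check conditions $(b)$ and $(c)$ of Lemma~\ref{lemcrit} for the $g_i$.

\medskip

\noindent{\bf Step 1: infinite places.} Let $\sigma\in\Gal(\Qbar/\Q)$. The entire functions $(g^\mu)^\sigma$ with $|\mu|=n$ generate the unit ideal, so they have no common zero. They define a holomorphic map from $\C$ to the image of the Veronese map $w\mapsto(w^\mu)_{|\mu|=n}$, $w\in\C^r\setminus\{0\}$. The Veronese map is an unramified covering of its image, and $g^\sigma$ is a lift near $0$. As $\C$ is simply connected, $g^\sigma$ is entire. Condition $(b)$ for $g_i$ now follows from the same condition for $g_i^n$.

\medskip

\noindent{\bf Step 2: finite places.} Fix $N\ge2$ and a finite place $v$. Let $\rho$ be as in Eq.~\eqref{eqnorm}, and
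$$M=M_{v,N}=\max\Big(1,\ \max_{y\in\mathcal F}\|y\|_{v,N}\Big).$$
We shall prove that
\begin{equation}\label{eqlocal}
\|g_i\|_{v,N}\le M^{n+6}\,|n|_v^{-2N}\qquad(1\le i\le r).
\end{equation}
Lemma~\ref{lemcrit} gives $\sum_v\log M_{v,N}=O(N)$, so \eqref{eqlocal} implies $(c)$.

For $\tau\in p^{\Q}$, let $T_\tau$ be the ring of power series over $\C_v$ which converge on the disc $|x|_v\le\tau$. It is a principal ideal domain, and its Gauss norm $|\cdot|_\tau$ is multiplicative. The norm of a vector or a matrix will be the maximum of the norms of its entries. We use repeatedly the following fact: if $y\in T_\tau$ is divisible by $x^N$ and $\tau'\le\tau$, then $|y|_{\tau'}\le(\tau'/\tau)^N|y|_\tau$. We denote by $[y]$ the truncation of a series $y$ to its terms of degree less than $N$. All congruences are modulo $x^N$.

Choose $\theta\in p^\Q$ with $\theta<M^{-1/N}$, and let $\tau_1=\rho\theta^2$. The matrix $\Delta=[\Pi]^2-[\Pi]$ satisfies $\Delta\equiv0$ and $|\Delta|_\rho\le M^2$, so that $|\Delta|_{\tau_1}<1$. The series
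$$\Pi_1=[\Pi]+(2[\Pi]-1)\sum_{k\ge1}\frac12\binom{2k}{k}(-\Delta)^k$$
has integer coefficients, hence it converges in $M_r(T_{\tau_1})$. We have $\Pi_1\equiv\Pi$ and $|\Pi_1|_{\tau_1}\le M$. Moreover
$$2\Pi_1-1=(2[\Pi]-1)(1+4\Delta)^{-1/2}\quad\mbox{and}\quad(2[\Pi]-1)^2=1+4\Delta,$$
so $\Pi_1$ is idempotent. Its trace is $\equiv1$, so its rank is $1$. Since $T_{\tau_1}$ is principal, $\Pi_1=u\,\tra w$ with $u,w\in T_{\tau_1}^r$. Scaling by a constant, we may assume that $|u|_{\tau_1}=1$, and then $|w|_{\tau_1}\le M$.

Consider the formal series $\lambda=\tra w\,g$ and $\lambda^*=\tra g^*u$. From $\Pi g=g$ and $\tra g^*g=1$ we get
\begin{equation}\label{eqlambda}
g\equiv\lambda u,\qquad\lambda\lambda^*\equiv1.
\end{equation}
Expand $\lambda^n$ by the multinomial formula and replace each $g^\mu$ by $[g^\mu]$. This gives $\Lambda\in T_{\tau_1}$ such that $\Lambda\equiv\lambda^n$ and $|\Lambda|_{\tau_1}\le M^{n+1}$. In the same way we obtain $\Lambda^*\in T_{\tau_1}$ such that $\Lambda^*\equiv(\lambda^*)^n$ and $|\Lambda^*|_{\tau_1}\le M$.

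Let $\tau_2=\tau_1\theta^{n+2}$. Since $\Lambda\Lambda^*\equiv1$, we have $|\Lambda\Lambda^*-1|_{\tau_2}<1$. Thus $\Lambda$ is a unit of $T_{\tau_2}$, which means that $\Lambda=\Lambda(0)(1+\varphi)$ with $\varphi(0)=0$ and $|\varphi|_{\tau_2}<1$. Now let $\tau_3=|n|_v^2\,\tau_2$, so that $|\varphi|_{\tau_3}<|n|_v^2$. The numbers $n^{2k}\binom{1/n}{k}$ are integers, hence the binomial series $(1+\varphi)^{1/n}$ belongs to $T_{\tau_3}$ and has norm $1$. By \eqref{eqlambda},
$$g\equiv\lambda(0)\,(1+\varphi)^{1/n}\,u,\qquad\mbox{with }|\lambda(0)|_v=|\Lambda(0)|_v^{1/n}\le M^2.$$
Consequently
$$\|g_i\|_{v,N}\le M^2(\rho/\tau_3)^N=M^2\,\theta^{-(n+4)N}\,|n|_v^{-2N}.$$
Letting $\theta$ tend to $M^{-1/N}$ yields \eqref{eqlocal}, and Proposition~\ref{proproots} is proved.
\end{proof}

\section{Structure of $\EE$}\label{sec3}

Algebraic groups are linear and defined over $\Qbar$, and $\calO(X)$ is the coordinate ring of an affine variety $X$. We need three classical facts on a connected algebraic group $G$:
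\begin{itemize}
\item[(G1)] Every unit of $\calO(G)$ is a constant multiple of a character \cite{rosenlicht}.
\item[(G2)] The group $\Pic G$ is finite, and there is an isogeny $\widetilde G\to G$ with $\widetilde G$ connected and $\Pic\widetilde G=0$ \cite[\S4]{kklv}.
\item[(G3)] Every $G$-torsor over the field $\Qbar(x)$ is trivial \cite[Theorem 1.9]{steinberg}.
\end{itemize}

\subsection{Picard--Vessiot rings}

Consider a differential system with coefficients in $\Qbar[z,1/z]$. Assume that it has a fundamental matrix $Y$ with entries in $\calN$, and that one of these entries is $\log z$. Choose $m\ge1$ such that all entries lie in $\Qbar((x))[\log z]$, where $x=z^{1/m}$. We let
$$B=\Qbar[x,1/x],\qquad R=B[Y_{i,j},\,1/\det Y],$$
and we call \emph{admissible} any ring $R$ obtained in this way. Lemma~\ref{lemrankone}, applied to $\det Y$, shows that $R\subset\calN\cap\Qbar((x))[\log z]$. Taking direct sums of systems, we see that any two admissible rings are contained in a third one. By Theorem~\ref{thandre} their union is $\calN$.

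The field of constants of $\Qbar((x))(\log z)$ is $\Qbar$. Hence $\Frac R$ is a Picard--Vessiot extension of $\Qbar(x)$. Let $G$ be its Galois group; it acts on $R$.

\begin{lem}\label{lemtorsor}
The group $G$ is connected, and there is a $G$-equivariant isomorphism of $B$-algebras $R\simeq B\otimes_{\Qbar}\calO(G)$.
\end{lem}

\begin{proof}
The action of $G$ defines a morphism $R\otimes_BR\to R\otimes_{\Qbar}\calO(G)$. It is surjective, since $\calO(G)$ is generated by the entries of $g\mapsto Y^{-1}g(Y)$ and by the inverse of the determinant. It becomes an isomorphism over $\Qbar(x)$, by the torsor theorem \cite[Theorem 1.28]{vdps}. As $R$ is torsion-free, hence flat, over $B$, the morphism is an isomorphism. No $x-c$ with $c\ne0$ is invertible in $R$, because the elements of $R$ are holomorphic on the universal cover of $\C^*$. Thus $R$ is faithfully flat over $B$, and $\Spec R$ is a $G$-torsor over $\Spec B$.

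Its quotient by $G^0$ is a connected \'etale cover of $\Spec B$, of degree $k=[G:G^0]$. So $R$ contains a $k$-th root of $x$. Since $R\subset\Qbar((x))[\log z]$, we get $k=1$.

By (G3) the torsor has a rational section. Its quotient by a Borel subgroup is proper over the smooth curve $\Spec B$, and therefore has a regular section. So the structure group reduces to a Borel subgroup, which is a successive extension of copies of $\Gm$ and $\Ga$. Torsors under $\Gm$ or $\Ga$ over the principal ideal domain $B$ are trivial, and the lemma follows.
\end{proof}

For $c\in\Qbar$, the substitution $\log z\mapsto\log z+c$ is a differential automorphism of $\Qbar((x))[\log z]$. It sends $Y$ to another fundamental matrix, so it preserves $R$. These substitutions form a subgroup $U\simeq\Ga$ of $G$. Since $\log z\in R$, we have
\begin{equation}\label{eqRU}
R=R^U[\log z],\qquad R^U=R\cap\Qbar((x))\subset\calE[x,1/x].
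\end{equation}
The map $g\mapsto g(\log z)-\log z$ is a morphism $G\to\Ga$ which restricts to an isomorphism on $U$. Let $H$ be its kernel. Then $G=H\rtimes U$, and $H$ is connected.

Let $Z=\Spec R/(x-1)$. It is a $G$-torsor over $\Qbar$. The subscheme
$$X=\Spec R/(x-1,\log z)$$
is an $H$-torsor, and $Z\simeq X\times U$. In particular $X\simeq Z/U$ is smooth and irreducible.

Let $R\subset R'$ be two admissible rings; we use a prime for the objects attached to $R'$. Then $x$ is a power of $x'$. The image of the restriction map $G'\to G$ has fixed field $\Frac R\cap\Qbar(x')$, which is $\Qbar(x)$ because $G$ is connected. Hence $G'\to G$ is surjective, and so is $H'\to H$. The natural maps $Z'\to Z$ and $X'\to X$ are equivariant, so they are surjective too.

\subsection{Evaluation at $z=1$}

We call \emph{layer} a subring of $\EE$ of the form $A=\ev(R)$, where $R$ is admissible. A layer will always be given together with $R$, and a \emph{larger} layer is one that comes from a ring $R'\supset R$. The ring $\EE$ is the directed union of its layers.

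\begin{prop}\label{proplayers}
Let $A=\ev(R)$ be a layer.
\begin{itemize}
\item[$(i)$] The map $\ev$ induces an isomorphism $\calO(X)\simeq A$.
\item[$(ii)$] Let $A'$ be a larger layer. Then the inclusion $A\subset A'$ corresponds to the map $X'\to X$. After a choice of base points, this map is a surjective morphism $H'\to H$ of connected algebraic groups.
\item[$(iii)$] Every unit of $A$ has the form $\alpha e^\beta$ with $\alpha\in\Qbar^*$ and $\beta\in\Qbar$.
\end{itemize}
\end{prop}

\begin{proof}
$(i)$ Clearly $\ev$ kills $x-1$ and $\log z$. By \eqref{eqRU}, it suffices to show that any $y\in R^U$ with $y(1)=0$ belongs to $(x-1)R$. Write $y=\sum_jx^jf_j(z)$, a finite sum with $j\in\Z$ and $f_j\in\calE$. The $E$-function $\sum_jf_j$ vanishes at $1$. Theorem~\ref{thbeukers} then shows that $y=(x-1)w$ with $w\in\calN$.

Choose an admissible ring $R'$ containing $R$ and $w$. As $x'-1$ divides $x-1$, the function $y$ vanishes on $Z'$. The map $Z'\to Z$ is surjective and $Z$ is reduced, so $y\in(x-1)R$.

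$(ii)$ This follows from $(i)$ and from the discussion above.

$(iii)$ By (G1), a unit of $A\simeq\calO(H)$ is a constant multiple of a character $\chi$ of $H$. The connected group $U$ acts trivially on the character group of $H$, so $\chi$ extends to $G$. Let $y\in R^\times$ correspond to $1\otimes\chi$ under Lemma~\ref{lemtorsor}. Every element of $G$ multiplies $y$ by a constant, so $y'/y\in R^G=B$. Lemma~\ref{lemrankone} gives $\ev(y)=\alpha e^\beta$. The restriction of $y$ to $X$ is a constant multiple of $\chi$, and $(iii)$ follows.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{sec4}

Proposition~\ref{proplayers}$(iii)$ determines the units of $\EE$. Each layer is the coordinate ring of a smooth variety, so it is integrally closed. Hence $\EE$ is integrally closed.

A non-zero element $\xi$ of a layer $A$ has a divisor $\dv\xi$ on $X$. The maps $X'\to X$ are smooth and surjective. Therefore the pull-back of a prime divisor is non-zero and reduced, and the pull-backs of two distinct prime divisors have no common component. It follows that pull-back commutes with taking the minimum of two divisors. It follows also that for non-zero $\xi,\xi'\in A$,
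\begin{equation}\label{eqdiv}
\xi\mbox{ divides }\xi'\mbox{ in }\EE\quad\Longleftrightarrow\quad\dv\xi\le\dv\xi'\mbox{ on }X.
\end{equation}
The rest of the proof is divided into three steps.

\bigskip

\noindent{\bf Step 1.} We first prove that divisors become principal.

\begin{prop}\label{propprincipal}
Let $A$ be a layer and $D$ an effective divisor on $X$. There exists a larger layer $A'$ such that the pull-back of $D$ to $X'$ is the divisor of an element of $A'$.
\end{prop}

\begin{proof}
Let $I\subset A$ be the invertible ideal of $D$, and let $h_1,\ldots,h_r$ be non-zero generators of $I$. By (G2) applied to $H$, we have $I^n=\xi A$ for some $n\ge1$ and $\xi\in A$.

Fix an isomorphism $R\simeq B\otimes\calO(G)$ as in Lemma~\ref{lemtorsor}. It identifies $Z$ with $G$, and $A=\calO(Z)^U$ with a subring of $\calO(G)$. The map $s(a)=1\otimes a$ is then a morphism of $\Qbar$-algebras
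$$s:A\longrightarrow R^U\subset\calE[x,1/x]\qquad\mbox{such that}\qquad\ev\circ s={\rm id}.$$
Write $s(\xi)=x^k\phi^n$ with $k\in\Z$ and $\phi\in\Qbar[[x]]^\times$. Let
$$g_i=x^\ell s(h_i)/\phi\qquad(1\le i\le r),$$
where $\ell\in\Z$ is chosen so that the $g_i$ are power series, not all vanishing at $0$. For $|\mu|=n$ we have $h^\mu/\xi\in A$ and
\begin{equation}\label{eqgmu}
g^\mu=x^{n\ell+k}\,s(h^\mu/\xi).
\end{equation}
The elements $h^\mu/\xi$ generate the unit ideal of $A$. Hence the $g^\mu$ belong to $\calE[x]$ and generate the unit ideal of $\calE[x,1/x]$.

Let us check that the $g_i$ are holonomic. The derivation $d/dx$ of $R$ commutes with $G$. On $B\otimes\calO(G)$ it therefore has the form
$$\frac{\partial}{\partial x}+\sum_jb_j(x)\,V_j,$$
where $b_j\in B$ and the $V_j$ are invariant vector fields on $G$. Let $\widetilde G\to G$ be as in (G2). The $V_j$ lift to invariant vector fields on $\widetilde G$, so the same formula extends $d/dx$ to $B\otimes\calO(\widetilde G)$. Every element of $\calO(\widetilde G)$ lies in a finite-dimensional subspace stable under left and right translations, hence under the $V_j$. Such an element is thus holonomic.

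Since $\Pic\widetilde G=0$, the ideal $I\calO(\widetilde G)$ has a generator $d$. By (G1) we have $\xi=c\chi d^n$, with $c\in\Qbar^*$ and $\chi$ a character of $\widetilde G$. Both $B\otimes\calO(\widetilde G)$ and $R[g_1,\ldots,g_r]$ embed over $R$ into an algebraic closure of $\Frac R$, to which $d/dx$ extends uniquely. In this field, \eqref{eqgmu} gives
$$g_i=(h_i/d)\,y_i\qquad\mbox{with}\qquad y_i^n=x^{n\ell+k}/(c\chi).$$
Each $V_j\chi/\chi$ is constant, so the logarithmic derivative of $y_i$ belongs to $B$. Since $h_i/d\in\calO(\widetilde G)$, the series $g_i$ is a product of two holonomic elements. So it is holonomic.

Proposition~\ref{proproots} now shows that $g_i\in\calE[x]$. Let $\gamma_i=g_i(1)\in\EE$. By \eqref{eqgmu} we have $\gamma^\mu=h^\mu/\xi$ for $|\mu|=n$, so there are $c_i\in\EE$ such that $\sum_ic_i\gamma_i=1$. Evaluating the identity $g_is(h_j)=g_js(h_i)$ gives $\gamma_ih_j=\gamma_jh_i$. Letting $\delta=\sum_ic_ih_i$, we deduce that $h_j=\gamma_j\delta$ for all $j$. Hence $IA'=\delta A'$ in any larger layer $A'$ which contains the $\gamma_i$ and the $c_i$.
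\end{proof}

Given non-zero $\xi,\xi'\in A$, apply Proposition~\ref{propprincipal} to $D=\min(\dv\xi,\dv\xi')$. By \eqref{eqdiv}, the element it provides is a greatest common divisor of $\xi$ and $\xi'$ in $\EE$.

\bigskip

\noindent{\bf Step 2.} We now determine the divisors which can split indefinitely. The characters of $H$ form a free abelian group of finite rank, and a primitive character has a connected kernel. We say that a prime divisor of $X\simeq H$ is \emph{toric} if it is a fibre of a primitive character.

\begin{lem}\label{lemtoric}
Let $H$ be a connected algebraic group, and $D$ a prime divisor of $H$ which is not toric. As $\pi:H'\to H$ runs through the surjective morphisms of connected algebraic groups, the number of irreducible components of $\pi^{-1}(D)$ remains bounded.
\end{lem}

\begin{proof}
The map $H'\to H'/(\ker\pi)^0$ is smooth with irreducible fibres, so it does not change the number of components. We may thus assume that $\pi$ is an isogeny. We extend scalars to $\C$, and denote by $D^\circ$ the smooth locus of $D$.

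The fundamental group $\Gamma$ of $H(\C)$ is abelian and finitely generated. Let $\Gamma_D\subset\Gamma$ be the image of the fundamental group of $D^\circ(\C)$. The components of $\pi^{-1}(D)$ correspond to the orbits of $\Gamma_D$ on a fibre of $\pi$, on which $\Gamma$ acts transitively. Their number is therefore at most $[\Gamma:\Gamma_D]$.

Assume that this index is infinite. Then some non-zero morphism $\Gamma\to\Z$ vanishes on $\Gamma_D$. The kernel of the map from $H$ to its largest torus quotient is an extension of a connected semisimple group by a unipotent group, and so has a finite fundamental group. Hence a non-zero multiple of our morphism is induced by a non-trivial character $\chi$. Then for every $k\ge1$ the \'etale cover $w^k=\chi$ of $D^\circ$ splits completely, so $\chi$ is a $k$-th power in the function field $\C(D)$. This forces $\chi$ to be constant on $D$. The primitive character of which $\chi$ is a power is then also constant on $D$, and $D$ is toric. This is a contradiction.
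\end{proof}

\noindent{\bf Step 3.} We conclude. By (G1) and Proposition~\ref{proplayers}$(iii)$, the character group of $H$ is identified with
$$A^\times/\Qbar^*\simeq\{\beta\in\Qbar,\ e^{\pm\beta}\in A\}.$$
Here we use the Hermite--Lindemann theorem, by which $\alpha e^\beta$ determines $\alpha$ and $\beta$. The toric divisors of $X$ are therefore the divisors $\dv(e^\beta-c)$, where $c\in\Qbar^*$ and $\beta$ is a primitive element of this group. Such a divisor is a coset of the kernel of the corresponding character, so it determines $\beta$ up to sign. We call $\Q\beta$ its support.

Let us prove the existence of \eqref{eqfacto}. Let $\xi\ne0$ belong to a layer $A$. Dividing by the equations of the toric components of $\dv\xi$, we write
$$\xi=\xi_0\prod_i(e^{\beta_i}-c_i),$$
where $\xi_0\in A$ and $\dv\xi_0$ has no toric component. Collect the factors $e^{\beta_i}-c_i$ which have a given support. The corresponding $\beta_i$ are integer multiples of a single $\beta$, so the product of these factors is a unit times a simple element. This provides $s_1,\ldots,s_r$.

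By Lemma~\ref{lemtoric} we can choose a larger layer in which the number of irreducible components of $\dv\xi_0$ is maximal. Each of these components remains a prime divisor in every still larger layer. By Proposition~\ref{propprincipal}, we may assume that each of them is the divisor of an element $p$. This element generates a prime ideal in all larger layers, hence also in $\EE$. So $\xi_0$ is a unit times a product of prime elements, and \eqref{eqfacto} follows.

It remains to prove uniqueness. Given two factorizations of $\xi$, we work in a layer which contains all their factors, as well as $e^{\pm\beta}$ for all the exponents $\beta$ involved. The divisor of a simple factor is non-zero, and its components are toric with the same support as this factor. On the other hand, the divisor of a prime element $p$ has no toric component. Otherwise $p$ would be divisible by some
$$e^\beta-c=(e^{\beta/2}-\sqrt c)(e^{\beta/2}+\sqrt c),$$
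which is a product of two non-units.

Consequently, in either factorization, the divisor of the simple factor with support $\Q\beta$ is the part of $\dv\xi$ carried by the toric divisors with that support. By \eqref{eqdiv}, the simple factors of the two factorizations agree up to units. After cancelling them we are left with two products of prime elements which are equal up to a unit, and these have the same factors up to order and units. The proof of Theorem~\ref{th1} is complete.

\section{Prime values of $E$-functions}\label{sec5}

In this section we prove Theorem~\ref{th2}. In both parts, it is enough to show that the divisor of the given number is a prime divisor in every sufficiently large layer.

\medskip

$(i)$ Replacing $z$ by $\alpha z$, we may assume that $\alpha=1$. Let $R$ be an admissible ring which contains the entries of $f=\tra(f_1,\ldots,f_n)$. Let $V\ne0$ be the $\Qbar$-vector space of the solutions of $Y'=MY$ in $R^n$.

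The Galois group of this system over $\Qbar(x)$ contains the identity component of its Galois group over $\Qbar(z)$. So it is transitive on non-zero solutions, and the system is irreducible over $\Qbar(x)$. The span of $V$ over $\Frac R$ is stable under $G$. It is therefore defined over $\Qbar(x)$, and it gives a non-zero subsystem. Hence $\dim V=n$, and $G$ acts transitively on $V\setminus\{0\}$.

The determinant of a basis of $V$ is multiplied by constants under $G$. Its value at $z=1$ is non-zero, since $1$ is not a singularity of the system. So it vanishes nowhere on $Z$, and evaluation at any point $o\in Z(\Qbar)$ is an isomorphism $V\simeq\Qbar^n$. Taking $o$ as a base point, the map $Z\to\mathbb A^n$ defined by $f$ becomes the orbit map $g\mapsto g(f)$ from $G$ onto $V\setminus\{0\}$.

Now $G$ is connected, and $\C^n\setminus\{0\}$ is simply connected because $n\ge2$. Hence the stabilizer of $f$ is connected. It contains $U$. The induced map
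$$X\simeq Z/U\longrightarrow\mathbb A^n\setminus\{0\},$$
whose coordinates are $f_1(1),\ldots,f_n(1)\in A$, is thus smooth and surjective with irreducible fibres. The pull-back of the prime divisor $P=0$ is then a prime divisor, as required.

\medskip

$(ii)$ In a layer which contains $e^{\pm\beta_1},\ldots,e^{\pm\beta_n}$, the numbers $e^{\beta_i}$ are constant multiples of independent characters of $H$. After a suitable choice of base point they define a surjective morphism $\pi:H\to\Gm^n$. It factors through the torus $T=H/(\ker\pi)^0$. For some $k\ge1$, the $k$-th power map of $\Gm^n$ factors as $\Gm^n\to T\to\Gm^n$. The inverse image in $T$ of the hypersurface $P=0$ is the image of the hypersurface $P(X_1^k,\ldots,X_n^k)=0$, so it is irreducible. It is reduced, because $T\to\Gm^n$ is \'etale. Finally $H\to T$ is smooth with irreducible fibres, so the pull-back to $H$ is a prime divisor.

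\section{Descent to a number field}\label{sec6}

We use two results of Fischler and Rivoal \cite[Theorem 2 and \S6]{liouville}. First, the formula $\sigma(f(1))=f^\sigma(1)$ defines an action of $\Gal(\Qbar/\Q)$ on the ring $\EE$. Second, the product map $\EE_\K\otimes_\K\Qbar\to\EE$ is an isomorphism. It follows that $\EE_\K$ is the ring of invariants of $\Gal(\Qbar/\K)$. Note that $\sigma(\alpha e^\beta)=\sigma(\alpha)e^{\sigma(\beta)}$.

To prove Theorem~\ref{th3}, let $\xi,\xi'\in\EE_\K$ be non-zero, and let $\delta$ be their greatest common divisor in $\EE$. Choose a finite Galois extension $\LL$ of $\K$ such that $\delta\in\EE_\LL$. For $\sigma\in\Gal(\LL/\K)$, the element $\sigma(\delta)\in\EE_\LL$ is also a greatest common divisor of $\xi$ and $\xi'$. By Theorem~\ref{th1},
$$\sigma(\delta)=\alpha_\sigma e^{\beta_\sigma}\delta$$
for a unique pair $(\alpha_\sigma,\beta_\sigma)\in\Qbar^*\times\Qbar$. Uniqueness shows that this pair is fixed by $\Gal(\Qbar/\LL)$. It shows also that $(\alpha_\sigma)$ and $(\beta_\sigma)$ are cocycles of $\Gal(\LL/\K)$, with values in $\LL^*$ and $\LL$ respectively.

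By the multiplicative and additive forms of Hilbert's Theorem 90, there exist $a\in\LL^*$ and $b\in\LL$ such that $\alpha_\sigma=a/\sigma(a)$ and $\beta_\sigma=b-\sigma(b)$. Then $\delta_0=ae^b\delta$ is invariant, so $\delta_0\in\EE_\K$.

If an element of $\EE_\K$ divides another one in $\EE$, the quotient is invariant and therefore lies in $\EE_\K$. Hence $\delta_0$ is a greatest common divisor of $\xi$ and $\xi'$ both in $\EE$ and in $\EE_\K$. This proves Theorem~\ref{th3}.

\bigskip

\noindent Keywords: $E$-functions, Ritt's theorem, Unique factorization, Greatest common divisors, Picard--Vessiot rings.

\medskip

\noindent MSC 2020: 11J91 (Primary), 13F15, 12H05 (Secondary)

\end{document}
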